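# The stabilization of Weil–Hecke traces on the intersection cohomology of orthogonal Shimura varieties at every prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Shimura varieties of special orthogonal groups over totally real fields. At every prime and every level, we express the trace of a Weil group element times a Hecke operator on intersection cohomology as a sum of stable trace formulas. This extends a theorem of Y. Zhu, which treats high powers of Frobenius at almost all primes over $\mathbb Q$. As an application, when there is one indefinite place, we obtain a functional equation for the Hasse–Weil $L$-function of each intersection cohomology group, bad factors included.

## Introduction

The Langlands–Kottwitz method aims to describe every local factor of the zeta function of a Shimura variety in automorphic terms. For the intersection cohomology of orthogonal Shimura varieties over $\mathbb Q$, Zhu [Zhu] proved the required comparison with the stable trace formula outside an unspecified finite set of primes. We prove it at all primes, including those of bad reduction.

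### The conjecture

Let $(G,\mathcal X)$ be a Shimura datum of dimension $D$, with reflex field $E$ and Hodge cocharacter $\mu$. Fix a prime $\ell$, an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$, an irreducible algebraic representation $\xi$ of $G_{\mathbb C}$, and a neat level $K$. Let $\mathbf{IH}^k$ be the $\ell$-adic intersection cohomology of the Baily–Borel compactification $\overline{\mathrm{Sh}}_K$ with coefficients in $\xi$. For $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/E)$ and a $K$-bi-invariant Hecke operator $f$ on $G(\mathbb A_f)$, put
$$\mathrm T(\sigma,f)=\sum_k(-1)^k\operatorname{Tr}(\sigma\times f\mid \mathbf{IH}^k).$$
Kottwitz [Ko90, §10] predicted these traces at hyperspecial primes. Inserting the test functions proposed by Haines–Kottwitz [Ha] and Scholze–Shin [SS] leads to the following statement. We suppress $z$-extensions.

**Conjecture.** For every finite place $\mathfrak p\nmid\ell$ of $E$, every $\tau$ in the Weil group $W_{E_\mathfrak p}$, and every $f$,
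$$\mathrm T(\tau,f)=\sum_H\iota(G,H)\,ST^H\big(f^H_\infty\cdot(z^H_\tau*f^H)\big).\tag{1}$$

Here $(H,s,\eta)$ runs through the elliptic endoscopic data, $ST^H$ is the geometric side of the stable trace formula, $f_\infty^H$ is Kottwitz's archimedean function, and $f^H$ is a transfer of $f$. If $\mathfrak p\mid p$, then $z_\tau^H$ is the element of the Bernstein center of $H(\mathbb Q_p)$ that acts on a representation with semisimple parameter $\lambda$ by
$$\|\tau\|^{-D/2}\operatorname{tr}r_{-\mu}\big(s^{-1}\eta\lambda(\tau)\big).\tag{2}$$

### The main result

Let $F$ be totally real, let $n\ge3$, and let $V$ be a quadratic space of dimension $n+2$ over $F$. Assume that $V$ has signature $(n,2)$ at a non-empty set $\Sigma$ of real places and is definite at the others. Let $G=\operatorname{Res}_{F/\mathbb Q}\mathrm{SO}(V)$, and let $\mathcal X$ be the product over $\Sigma$ of the spaces of oriented negative planes. This datum is of abelian type, $D=n|\Sigma|$, and $\mathrm{Gal}(\overline{\mathbb Q}/E)$ is the stabilizer of $\Sigma$.

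**Theorem 1.**

1. *The Conjecture holds for $(G,\mathcal X)$, for all $K$ and $\xi$.*
2. *Suppose that $n$ is odd, or that the last coordinate of the highest weight of $\xi$ is non-zero at every real place of $F$. Then the semisimplification of $\mathbf{IH}^k$ is de Rham at each $\mathfrak p\mid\ell$, and (1) holds there for the action of $\tau$ on its Weil–Deligne representation.*

### Some remarks

Zhu's theorem [Zhu, Cor. 8.17.5] is the case where $F=\mathbb Q$, the space $V$ contains an isotropic plane, $p$ avoids a finite set depending on $f$, and $\tau$ is a high power of Frobenius. It is an input to our proof. Theorem 1 allows $p=2$, groups that are ramified or not quasi-split at $p$, arbitrary Hecke operators at $p$, and elements of inertia. For even $n$, neither $f$ nor $\xi$ has to be invariant under the outer automorphism.

Unlike Zhu's theorem, ours uses Arthur's classification [Ar13]. By [AGIKMS] and Halleck-Dubé's proof of the twisted weighted fundamental lemma [HD], that classification is now unconditional.

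At hyperspecial primes, Morel [Mo] proved (1) for Siegel and unitary similitude varieties, and Kisin–Shin–Zhu [KSZ] proved its analogue for compactly supported cohomology in abelian type. At bad primes, Scholze–Shin [SS] treated certain compact unitary varieties, and Caraiani–Hamann–Zhang [CHZ] obtained a Mantovan formula for intersection cohomology in PEL types A and C. When $F=\mathbb Q$ and $G$ is quasi-split at all finite places, [Zhu, Cor. 9.8.10] already describes the semisimplified Galois action, under regularity and symmetry assumptions if $n$ is even.

We do not prove the Conjecture for other Shimura data, nor part 2 without its hypothesis on $\xi$.

### Application: the Hasse–Weil $L$-functions

For a representation $\pi_v$ of a general linear group over $F_v$, let $\lambda_{\pi_v}$ be the semisimple representation of $W_{F_v}$ underlying its Weil–Deligne parameter.

**Theorem 2.** *Assume $|\Sigma|=1$, so that $E=F$. For each $k$ there are integers $m_{\pi,k}$, almost all zero and independent of $\ell$, indexed by self-dual cuspidal automorphic representations $\pi$ of general linear groups over $F$, such that*
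$$[\mathbf{IH}^k]=\sum_\pi m_{\pi,k}\,\big[\lambda_{\pi_v}\otimes\|\cdot\|^{-k/2}\big]$$
*in the Grothendieck group of $W_{F_v}$, for every finite $v\nmid\ell$.*

*Form $\Lambda(\mathbf{IH}^k,s)$ and $\varepsilon(s)$ from the usual local factors at all finite $v$, each computed with some $\ell$ prime to $v$, and from the archimedean factors of $\prod_\pi L(s-k/2,\pi)^{m_{\pi,k}}$. Then $\Lambda(\mathbf{IH}^k,s)$ is meromorphic on $\mathbb C$, and*
$$\Lambda(\mathbf{IH}^k,s)=\varepsilon(s)\,\Lambda\big((\mathbf{IH}^k)^\vee,1-s\big).$$

In comparison, [Zhu, Thm. 9.7.5] concerns the partial zeta function, for $G$ quasi-split at all finite places.

### Reduction to good primes

We show that the right side of (1), for all $\mathfrak p$ and $\tau$ at once, is the restriction of one continuous function $\mathrm S(\cdot,f)$ on the global Galois group. Chebotarev's theorem then reduces (1) to almost all primes. For particular isotypic components of compact Shimura varieties, this passage from good to bad primes is familiar; see [PeH] and [DHKZ]. We carry it out on the endoscopic groups, so that no multiplicity formula for $G$ is needed.

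### Leitfaden

Section 1 defines the test functions. Sections 2–4 construct $\mathrm S$ and prove Theorem 1 for the varieties considered by Zhu. Sections 5 and 6 supply the good-prime comparison for the remaining varieties. Section 7 proves Theorem 2.

### Conventions and notations

We write $\Gamma_F$ for the absolute Galois group and $\Phi_v$ for any lift of the geometric Frobenius, so that $\|\Phi_v\|=q_v^{-1}$. The distributions $ST^H$, their elliptic parts $ST^H_e$, and the Haar measures are those of [Zhu, §§8.3–8.4]. An *exponential sum* is a function $a\mapsto\sum c_i\alpha_i^a$ on $\mathbb Z$, with finitely many $\alpha_i\in\mathbb C^\times$.

## 1. The test functions

**1.1.** Let $J=\mathrm{SO}(U)$ be a quasi-split special orthogonal group. Its $L$-group has a standard representation $\mathrm{Std}$ of dimension $N_J=2\lfloor\dim U/2\rfloor$. The endoscopic groups we meet are products $J'=J_1\times J_2$ of such groups of the same parity. They come with $L$-embeddings satisfying $\mathrm{Std}\circ\eta=\mathrm{Std}\oplus\mathrm{Std}$ [Zhu, §5.4].

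**1.2.** Work over a non-archimedean completion $F_v$. For a Langlands or Arthur parameter $\phi$ of $J$, let $\lambda_\phi$ be the representation of $W_{F_v}$ obtained from $\mathrm{Std}\circ\phi$ by mapping $w$ to $\operatorname{diag}(\|w\|^{1/2},\|w\|^{-1/2})$ in each copy of $\mathrm{SL}_2$. If $\pi$ has Langlands parameter $\phi$ in Arthur's correspondence, put $\lambda_\pi=\lambda_\phi$. Outer automorphisms do not change $\lambda_\pi$. We use three known facts.

* **(L1)** If $\pi$ is a subquotient of the normalized induction of $\sigma_1\otimes\dots\otimes\sigma_r\otimes\pi_0$, where the $\sigma_i$ are representations of general linear groups, then $\lambda_\pi=\lambda_{\pi_0}\oplus\bigoplus_i(\lambda_{\sigma_i}\oplus\lambda_{\sigma_i}^\vee)$. See [Mou]; this also follows from [DHKZ, §1.3].
* **(L2)** Each bounded parameter $\phi'$ of $J'$ has stable characters attached to it (one, or several related by outer automorphisms), which are combinations of members of its packet. Their transfers to $J$ are combinations of members of the packet of $\eta\circ\phi'$. A function killed by all these stable characters has zero stable orbital integrals. See [Ar13, Thm. 2.2.1], and [Ar13, §8.4] for functions not invariant under outer automorphisms.
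* **(L3)** If $\pi$ is a constituent of a member of the Arthur packet of $\psi$, then $\lambda_\pi=\lambda_\psi$. See [Mœ, §4.1]; the unbounded case follows by (L1).

**Definition 1.3.** Let $\tau\in W_{F_v}$. By (L1), the function $\pi\mapsto\operatorname{tr}\lambda_\pi(\tau)$ is regular on the Bernstein variety. We denote by $z^J_{v,\tau}$ the corresponding element of the Bernstein center.

**Lemma 1.4.** *If $h'$ is a transfer of $h\in C_c^\infty(J(F_v))$ to $J'$, then $(z^{J_1}_{v,\tau}+z^{J_2}_{v,\tau})*h'$ is a transfer of $z^J_{v,\tau}*h$.*

*Proof.* Let $h''$ be a transfer of $z^J_{v,\tau}*h$, and let $\Theta$ be a stable character attached to $\phi'$. The two central elements act by the same scalar $c$ on the packets of $\phi'$ and $\eta\circ\phi'$. Hence
$$\Theta(h'')=c\,\Theta(h')=\Theta\big((z^{J_1}_{v,\tau}+z^{J_2}_{v,\tau})*h'\big).$$
Now apply the last assertion of (L2). ∎

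**1.5.** The elliptic endoscopic groups of $G$ are $H=\operatorname{Res}_{F/\mathbb Q}(J^+\times J^-)$. Each component of $s$ acts by $\pm1$ on the standard representation of $\widehat{J^\pm}$.

The function $f^H_\infty$ of [Ko90, §7] is zero unless $H(\mathbb R)$ has a compact maximal torus. In that case
$$f^H_\infty=\sum_\varphi b(\varphi)\,h_\varphi,\qquad b(\varphi)=\pm1.$$
Here $\varphi=(\varphi^+,\varphi^-)$ runs through the discrete parameters for which $\eta\circ\varphi$ is the parameter attached to $\xi^\vee$, and $h_\varphi$ is the average of the pseudo-coefficients of the packet of $\varphi$.

We normalize the transfer factor over $\mathbb A_f$ so that, together with Kottwitz's archimedean factor, it satisfies the product formula [Zhu, §8.4]. If $H$ is ramified at a prime where $f$ is the unit of a hyperspecial Hecke algebra, we take $f^H=0$, as we may by [Ko86, Prop. 7.5]. Thus only finitely many $H$ occur.

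**Definition 1.6.** Fix an embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_p$ inducing $\mathfrak p$. An element $\sigma\in\Gamma_E$ permutes $\Sigma\subset\operatorname{Hom}(F,\overline{\mathbb Q})$. If $C$ is a cycle and $u\in C$, then $\sigma^{|C|}$ fixes $u(F)$ and so defines a conjugacy class $\sigma_C$ in $\Gamma_F$. For $\tau\in W_{E_\mathfrak p}$ we have $\tau_C\in W_{F_{v_C}}$, where $v_C\mid p$ is the place induced by $u$. Set
$$z^H_\tau=\prod_C\|\tau_C\|^{-n/2}\Big(z^{J^+}_{v_C,\tau_C}+(-1)^{|C|}\,z^{J^-}_{v_C,\tau_C}\Big).$$

Since $s^2=1$ and $r_{-\mu}=\bigotimes_\Sigma\mathrm{Std}$ is a tensor induction, this element acts by (2). By Lemma 1.4 with $J'=J$, the right side of (1) does not depend on the choice of $f^H$.

**1.7.** For almost all primes $q$, the fundamental lemma lets us take the unit element as the $q$-component of $f^H$. Kottwitz's test function for $\Phi_\mathfrak q^a$, where $\mathfrak q\mid q$, replaces this component by the spherical function with Satake transform (2); see [Ko90, §9] and the proof of [Zhu, Prop. 7.4.2]. It is therefore $f^H_\infty\cdot(z^H_{\Phi_\mathfrak q^a}*f^H)$.

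## 2. Spectral expansion

**2.1.** Let $J=\mathrm{SO}(U)$ be quasi-split over $F$, with a compact maximal torus at every real place. Let $\varphi$ be a discrete parameter of $J(F\otimes\mathbb R)$. We call the entries of the infinitesimal character of $\mathrm{Std}\circ\varphi$ at a real place its *weights*. They have the form
$$\pm x_1,\dots,\pm x_{N_J/2},\qquad x_1>\dots>x_{N_J/2}\ge0,\qquad x_i\in\tfrac12\dim U+\mathbb Z.$$
Thus non-zero weights are simple, and $0$ has multiplicity $0$ or $2$.

Let $\Psi(J,\varphi)$ be the set of Arthur's discrete parameters $\psi=\boxplus_i\pi_i[d_i]$ for $J$ that have these weights. Let $\mathfrak Z_J$ be the polynomial algebra on the symbols $z^J_{v,\tau}$, for all finite $v$ and all $\tau$. It acts on $C_c^\infty(J(\mathbb A_{F,f}))$. Each $\psi$ defines a character of $\mathfrak Z_J$ by
$$\chi_\psi(z^J_{v,\tau})=\operatorname{tr}\lambda_{\psi_v}(\tau).$$
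Distinct $\psi$ give distinct characters [JS]. We extend this notation to products of such groups.

**2.2.** Let $J_0$ be an inner form of $J$, and let $h_\infty$ be a combination of pseudo-coefficients of members of the packet of $\varphi$. Its transfer $h'_\infty$ to an elliptic endoscopic group $J'$ is a combination of the $h_{\varphi'}$ with $\eta\circ\varphi'\sim\varphi$. It is zero if $J'(F\otimes\mathbb R)$ has no compact maximal torus. For every finite-adelic test function $h$,
$$\operatorname{Tr}\big(h_\infty h\mid L^2_{\rm disc}(J_0)\big)=\sum_{J'}\iota(J_0,J')\,ST^{J'}(h'_\infty h').\tag{3}$$

This is Arthur's stabilization of the discrete part of the trace formula. The contributions of proper Levi subgroups vanish because the infinitesimal character is regular [Ar89, §3]. The stable terms equal $ST^{J'}$ by the theorem of Kottwitz and Z. Peng [PeZ]; see [Zhu, §9.1].

**Proposition 2.3.** *Let $J$ be a product of groups as in §2.1, and let $h\in C_c^\infty(J(\mathbb A_{F,f}))$. There are unique numbers $c_\psi(h_\varphi h)$, almost all zero, such that*
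$$ST^J\big(h_\varphi\cdot(z*h)\big)=\sum_{\psi\in\Psi(J,\varphi)}c_\psi(h_\varphi h)\,\chi_\psi(z)\qquad\text{for all }z\in\mathfrak Z_J.$$

*Proof.* Uniqueness is linear independence of characters. Since $ST$ is multiplicative on products, it suffices to treat one factor $J$. We use induction on $N_J$, and apply (3) with $J_0=J$ to $h_\varphi\cdot(z*h)$.

Only finitely many discrete automorphic representations $\Pi$ satisfy $\operatorname{Tr}\Pi(h_\varphi h)\neq0$, because the level and infinitesimal character are fixed. By [Ar13, Thm. 1.5.2], each is a constituent of a member of the packet of a discrete parameter $\psi$. This parameter has the weights of $\varphi$ (cf. [Zhu, Lem. 9.5.5]). By (L3), $z$ acts on $\Pi$ by $\chi_\psi(z)$. So the left side of (3) has the required form.

On the right, $J'=J$ gives the term we want. If $J'=J_1\times J_2$ is proper, Lemma 1.4 and induction express its term as a finite combination of the $\chi_{\psi_1\boxplus\psi_2}(z)$. The weights of $\psi_1$ and $\psi_2$ together are those of $\varphi$, so they are disjoint by §2.1. Hence $\psi_1\boxplus\psi_2$ is multiplicity free and belongs to $\Psi(J,\varphi)$. ∎

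We extend $c_\psi$ linearly to combinations of the $h_\varphi$.

## 3. Galois representations

**Proposition 3.1.** *Let $J=\mathrm{SO}(U)$ be as in §2.1, with $\dim U\equiv n\bmod 2$. Let $\pi[d]$ be a summand of some $\psi\in\Psi(J,\varphi)$, and let $k\in\{n-d+1,n-d+3,\dots,n+d-1\}$. There is a continuous semisimple $\ell$-adic representation $\rho_{\pi,k}$ of $\Gamma_F$ such that*
$$\operatorname{tr}\rho_{\pi,k}(\tau)=\|\tau\|^{-k/2}\operatorname{tr}\lambda_{\pi_v}(\tau)\qquad(v\nmid\ell,\ \tau\in W_{F_v}).\tag{4}$$
*If $0$ is nowhere a weight of $\varphi$, then $\rho_{\pi,k}$ is de Rham at $v\mid\ell$, and its Weil–Deligne representation satisfies (4).*

In the irregular case, the construction of such representations by congruences is known; see [BP] and its references. We need (4) at ramified places, so we give a proof by Taylor's method [Tay].

*Proof.* The representation $\pi\otimes|\det|^{-k/2}$ has integral infinitesimal character. If $\pi$ is regular at every real place, all the assertions are known: see [BLGGT1, Thm. 2.1.1], and [BLGGT2] for $v\mid\ell$. This covers the last sentence of the proposition.

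Suppose that $\pi$ has a repeated weight at some place. By §2.1, $\dim U$ is even, $d=1$, and the repeated weight is $0$. Thus $\pi$ is of orthogonal type and has even degree $N$, and $k=n$ is even. Up to a Tate twist, it suffices to construct a representation satisfying (4) with $k=0$.

*Step 1: the central character of $\pi$ is $\mathrm{sgn}^{N/2}$ at each real place $u$.* By Clozel's purity lemma [Cl, Lem. 4.9], the parameter at $u$ of each $\pi_i$ in $\psi$ is a sum of characters of order at most two and of representations $I_x=\operatorname{Ind}(z/\bar z)^x$ with $x>0$. We have $\det I_x=\mathrm{sgn}^{2x+1}$.

If $0$ is not a weight of $\pi_u$, only $I_x$ with $x\in\mathbb Z$ occur in $\pi_u$, and the claim follows. Otherwise $0$ is a double weight of $\pi_u$, so it is a weight of no other summand. The rest of $\psi_u$ is then a sum of terms $I_x[d_i]$ with $2x+1\equiv d_i\bmod 2$. Each has dimension $2d_i$ and determinant $\mathrm{sgn}^{d_i}$. As $J(F_u)$ has a compact maximal torus, $\det\psi_u=\mathrm{sgn}^{N_J/2}$, and the claim follows again.

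If $N=2$, it follows that $\pi$ is induced from an algebraic Hecke character of a CM extension, and class field theory applies. Assume from now on that $N\ge4$.

*Step 2: passage to a definite group.* Let $F'/F$ be a totally real quadratic extension for which the base change $\pi_{F'}$ is cuspidal. This excludes finitely many $F'$. The representation $\pi_{F'}$ is of orthogonal type, since its archimedean parameters contain an orthogonal $I_x$ with multiplicity one.

Take a quasi-split quadratic space over $F$ of dimension $N$ whose discriminant is given by the central character of $\pi$, and extend scalars to $F'$. By Step 1, its real completions can be replaced by positive definite spaces of the same discriminant. The Hasse invariant changes by the same sign at the two places above each real place of $F$, so the product formula is preserved. We obtain a special orthogonal group $J_0$ over $F'$ that is compact at infinity and quasi-split at all finite places.

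Taïbi's multiplicity formula [Ta, Thm. 4.0.1] applies to $J_0$. Together with (L3), it has two consequences.

* Every automorphic representation $\Pi'$ of $J_0$ has a discrete parameter $\psi'$ with the same infinitesimal character, and $\lambda_{\Pi'_w}=\lambda_{\psi'_w}$ for all finite $w$.
* Some automorphic representation $\Pi$ has parameter $\pi_{F'}$, since the component group of this parameter is trivial.

*Step 3: congruences.* Fix a finite place $w_0\nmid\ell$ of $F'$ and an element $\tau\in W_{F'_{w_0}}$. Choose a neat level $K^\ell=\prod_{w\nmid\ell}K_w$ at which $\Pi$ has invariants. Let $Q$ be a finite set of places, containing those above $\ell$, outside which $K_w$ is hyperspecial. Let $\mathcal O$ be the ring of integers of a large finite extension of $\mathbb Q_\ell$ containing all square roots of rational numbers.

For $w\notin Q$, the element $z_{w,\Phi_w}$ defines a Hecke operator $A_w$ with coefficients in $\mathcal O$, because the Satake isomorphism is defined over $\mathbb Z[q_w^{\pm1/2}]$. For some $e\geq 0$, the element $\ell^e z_{w_0,\tau}$ defines a Hecke operator $Z$ of level $K_{w_0}$ with coefficients in $\mathcal O$. Let $P$ be the polynomial ring over $\mathcal O$ on $Z$ and the $A_w$.

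Let $Y$ be the algebraic representation dual to $\Pi_\infty$. Let $Y'$ be one whose highest weight has non-zero last coordinate at every real place. Choose $\mathcal O$-lattices in both. Given $r\geq1$, choose a level $K_\ell$ at which $\Pi$ has invariants, which preserves both lattices and acts trivially on them modulo $\ell^r$.

Let $M(Y)$, $M(Y')$ and $M(1)$ be the modules of lattice-valued algebraic automorphic forms of level $K^\ell K_\ell$. They are free over $\mathcal O$. By neatness, both $M(Y)/\ell^r$ and $M(Y')/\ell^r$ are non-empty direct sums of copies of the $P$-module $M(1)/\ell^r$.

The eigencharacter $\theta:P\to\mathcal O$ of $\Pi$ has a primitive eigenvector in $M(Y)$. An element of $P$ that kills $M(Y')$ kills $M(1)/\ell^r$, hence kills $M(Y)/\ell^r$. Therefore $\theta\bmod\ell^r$ factors through the image $P'$ of $P$ in $\operatorname{End}M(Y')$.

The ring $P'$ is finite over $\mathcal O$ and embeds in $\prod_{\Pi'}\overline{\mathbb Q}_\ell$, the product being over the representations contributing to $M(Y')$. Their parameters have only regular summands. So the regular case gives a continuous $N$-dimensional pseudocharacter $\vartheta'$ of $\Gamma_{F'}$, valued in this product, with
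$$\vartheta'(\Phi_w)=A_w\quad(w\notin Q),\qquad \ell^e\vartheta'(\tau)=Z.$$
By Chebotarev's theorem it takes values in the closed subring $P'$. Composing with $\theta\bmod\ell^r$ gives pseudocharacters valued in $\mathcal O/\ell^r$. They are compatible as $r$ varies, again by Chebotarev's theorem.

By [Tay, Thm. 1], their limit is the trace of a continuous semisimple representation $\rho_{F'}$. It is determined by its Frobenius traces, so it does not depend on $(w_0,\tau)$. Moreover $\ell^e\operatorname{tr}\rho_{F'}(\tau)=\theta(Z)$. Thus $\rho_{F'}$ satisfies (4) for $\pi_{F'}$ at every finite place prime to $\ell$.

*Step 4: descent.* By Chebotarev's theorem, the $\rho_{F'}$ are $\mathrm{Gal}(F'/F)$-invariant and agree over composita. Every finite place of $F$ splits in infinitely many of the $F'$. Under these conditions the patching lemma [So] gives a semisimple representation of $\Gamma_F$ restricting to each $\rho_{F'}$. To check (4) at $v$, choose $F'$ split at $v$. ∎

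**3.2.** Let $\rho_{\pi[d]}=\bigoplus_k\rho_{\pi,k}$, with $k$ as in Proposition 3.1, and let $\rho_\psi=\bigoplus_i\rho_{\pi_i[d_i]}$. Then
$$\operatorname{tr}\rho_\psi(\tau)=\|\tau\|^{-n/2}\chi_\psi(z^J_{v,\tau})\qquad(v\nmid\ell,\ \tau\in W_{F_v}).\tag{5}$$

## 4. The main identity

**4.1.** For $\sigma\in\Gamma_E$, define the finite sum
$$\mathrm S(\sigma,f)=\sum_H\iota(G,H)\sum_{\psi=(\psi^+,\psi^-)}c_\psi(f^H_\infty f^H)\prod_C\Big(\operatorname{tr}\rho_{\psi^+}(\sigma_C)+(-1)^{|C|}\operatorname{tr}\rho_{\psi^-}(\sigma_C)\Big).$$

Let $R_\psi$ be the tensor induction of $\rho_{\psi^+}\oplus\rho_{\psi^-}$ along the $\Gamma_E$-set $\Sigma$. It carries the commuting involution $s=\bigotimes_\Sigma(1,-1)$, and the product over $C$ is $\operatorname{tr}(s\sigma\mid R_\psi)$. Hence $\mathrm S(\cdot,f)$, like $\mathrm T(\cdot,f)$, is a finite linear combination of characters of continuous representations of $\Gamma_E$.

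By Proposition 2.3, Definition 1.6 and (5),
$$\mathrm S(\tau,f)=\sum_H\iota(G,H)\,ST^H\big(f^H_\infty\cdot(z_\tau^H*f^H)\big)\qquad(\mathfrak p\nmid\ell,\ \tau\in W_{E_\mathfrak p}).\tag{6}$$

**Theorem 4.2.** *We have $\mathrm T(\sigma,f)=\mathrm S(\sigma,f)$ for all $\sigma\in\Gamma_E$.*

**Lemma 4.3.** *Let $\theta$ be a finite linear combination of characters of continuous $\ell$-adic representations of $\Gamma_E$. Suppose that for almost all $\mathfrak q$ we have $\theta(\Phi_\mathfrak q^a)=0$ for all large $a$. Then $\theta=0$.*

*Proof.* The function $a\mapsto\theta(\Phi_\mathfrak q^a)$ is an exponential sum, so it also vanishes at $a=1$. The elements $\Phi_\mathfrak q$ are dense in $\Gamma_E$. ∎

**4.4.** Suppose that $F=\mathbb Q$ and that $V$ contains an isotropic plane. By §1.7 and (6), Zhu's theorem [Zhu, Cor. 8.17.5] says that $\mathrm T-\mathrm S$ satisfies the hypothesis of Lemma 4.3. This proves Theorem 4.2 in that case.

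For the other cases we start from [KSZ, Thm. 1]. Let $\mathrm T_c$ be the analogue of $\mathrm T$ for the compactly supported cohomology of $\mathrm{Sh}_K$. For almost all $\mathfrak q$ and all large $a$,
$$\mathrm T_c(\Phi_\mathfrak q^a,f)=\sum_H\iota(G,H)\,ST_e^H\big(f^H_\infty\cdot(z^H_{\Phi^a_\mathfrak q}*f^H)\big).\tag{7}$$
We shall also use that, at almost all primes, the local system $\mathcal L$ attached to $\xi$ is pure of weight zero [Pi, Prop. 5.6.2]. Consequently $\mathbf{IH}^k$ is pure of weight $k$ there.

**4.5. Proof of Theorem 1 from Theorem 4.2.** Part 1 follows from (6).

Under the hypothesis of part 2, the $R_\psi$ are de Rham above $\ell$ by Proposition 3.1. By linear independence of characters, Theorem 4.2 is an identity in the complexified Grothendieck group of $\Gamma_E$. When $f$ is the unit, purity excludes cancellation between degrees. So every constituent of $\mathbf{IH}^k$ occurs in some $R_\psi$ and is de Rham.

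For general $f$, apply the additive functional $R\mapsto\operatorname{tr}(\tau\mid\mathrm{WD}(R))$ to the identity. The functor $D_{\rm pst}$ commutes with tensor products, so the trace of $s\tau$ on $\mathrm{WD}(R_\psi)$ is again the product over cycles. The last assertion of Proposition 3.1 then gives the right side of (1), exactly as in (6). ∎

## 5. A vanishing result, case $F\neq\mathbb Q$

**5.1.** Assume $F\ne\mathbb Q$. Every proper Levi subgroup of $H$ has a factor $\operatorname{Res}_{F/\mathbb Q}\mathrm{GL}_r$, whose center has larger real rank than rational rank. It is therefore not cuspidal, and $ST^H=ST^H_e$. By (6), (7) and Lemma 4.3, it suffices to prove that $\mathrm T$ and $\mathrm T_c$ agree on $\Phi_\mathfrak q^a$ for almost all $\mathfrak q$.

This is clear if $V$ is anisotropic. So assume that $V$ is isotropic; then $E=\mathbb Q$. Let $j:\mathrm{Sh}_K\to\overline{\mathrm{Sh}}_K$ be the inclusion. For $r=1,2$, let $Z_r$ be the union of the boundary strata attached to isotropic subspaces of dimension $r$. The next lemma uses the cohomology classes coming from units, familiar from Harder's work on Hilbert modular varieties.

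**Lemma 5.2.** *At each neat level there is a section $\kappa$ of $(R^1j_*\overline{\mathbb Q}_\ell)|_{Z_r}$, defined over $\mathbb Q$ and compatible with pull-back by Hecke maps, such that cup product with $\kappa$ makes $(R^\bullet j_*\mathcal L)|_{Z_r}$ an exact complex.*

*Proof.* Represent $x\in Z_r(\mathbb C)$ by $(y,g)$, where $y$ lies in the boundary component of an isotropic subspace $I$. The stalk of $R^\bullet j_*\mathcal L$ at $x$ is $H^\bullet(\Gamma_x,\xi)$, where $\Gamma_x$ is the stabilizer of $y$ in $G(\mathbb Q)\cap gKg^{-1}$.

By neatness, $\Gamma_x$ acts on $I$ by scalars, through a character $\epsilon:\Gamma_x\to\mathcal O_F^\times$. Its quotient by its unipotent part is an arithmetic subgroup $\Gamma_L$ of
$$L=\operatorname{Res}_{F/\mathbb Q}\big(\mathbb G_m\times\mathrm{SO}(I^\perp/I)\big).$$
Fix a non-zero homomorphism $\kappa_0:\mathcal O_F^\times\to\mathbb Z$, which exists since $F\ne\mathbb Q$. The classes $\kappa_x=\kappa_0\circ\epsilon$ define a section over $\mathbb C$.

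*Exactness.* Let $\mathfrak n$ be the Lie algebra of the unipotent radical of the stabilizer of $I$. The spectral sequence
$$H^a(\Gamma_L,H^b(\mathfrak n,\xi))\Rightarrow H^{a+b}(\Gamma_x,\xi)$$
degenerates [Pi, §5.2]. So it suffices to prove exactness on $H^\bullet(\Gamma_L,Y)$ for an algebraic representation $Y$ of $L$.

Choose $\gamma\in\Gamma_L$ in the central torus with $\kappa_x(\gamma)\ne0$. Then $\langle\gamma\rangle\times\ker\kappa_x$ is normal of finite index in $\Gamma_L$. As $\gamma$ acts semisimply on $Y$, the cohomology of this subgroup is
$$H^\bullet(\langle\gamma\rangle)\otimes H^\bullet(\ker\kappa_x,Y^\gamma).$$
Cup product with $\kappa_x$ is exact on it, and remains so on the invariants of the finite quotient.

*Invariance.* Let $\tilde x=(y,g)$ be the point above $x$ in the limit of the compactifications over all levels. The monodromy of the tower maps the local étale fundamental group at $x$ onto the stabilizer $K_{\tilde x}\subset K$, which is the closure of $g^{-1}\Gamma_xg$.

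At each finite place $v$ of $F$, the subspace $g^{-1}I_v$ is the only isotropic $r$-dimensional subspace stable under $K_{\tilde x}$; this is already true for its unipotent part. The group $K_{\tilde x}$ acts on these subspaces by a character valued in the adelic closure of $\mathcal O_F^\times$. By Chevalley's theorem on units, this closure is the profinite completion, so $\kappa_0$ extends to it continuously with values in $\mathbb Z_\ell$.

Thus $\kappa_x$ is the pull-back of a character of $K_{\tilde x}$ that depends only on this subgroup of $G(\mathbb A_f)$, compatibly with conjugation and with passage to open subgroups. The action of $G(\mathbb A_f)$ on the tower is defined over $\mathbb Q$. Hence $\kappa$ is Galois invariant and compatible with Hecke maps. ∎

**Proposition 5.3.** *For almost all $q$ and all $a$, we have $\mathrm T(\Phi_q^a,f)=\mathrm T_c(\Phi_q^a,f)$.*

*Proof.* We may assume that $f$ is a double coset, given by finite maps $p_1,p_2:\overline{\mathrm{Sh}}_{K'}\to\overline{\mathrm{Sh}}_K$. By spreading out and generic base change, for almost all $q$ we may work over $\mathbb F_q$, with $\mathcal L$ pure and Lemma 5.2 still valid.

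The functor $\mathcal C=p_{2*}p_1^*$ is exact for the ordinary $t$-structure and right exact for the perverse one. It preserves the condition of having weights $\le w$. It also commutes with restriction to, and extension by zero from, $\mathrm{Sh}_K$ and each $Z_r$.

Call a *pair* a mixed complex $\mathcal K$ with a map $u:\mathcal C\mathcal K\to\mathcal K$. Let $\mathrm{Lef}(\mathcal K)$ be the alternating trace of $\Phi_q^a u$ on its cohomology. The Hecke operator on $\mathcal L$ extends uniquely to $j_!\mathcal L$, to $Rj_*\mathcal L$ and to the intersection complex, making them pairs.

Right exactness gives natural maps $\mathcal C\,{}^pH^i\mathcal K\to{}^pH^i\mathcal C\mathcal K$, so ${}^pH^i\mathcal K$ is functorially a pair. Its weight filtration is preserved, since $\mathcal C$ does not raise weights. Set
$$\mathrm{Lef}_w(\mathcal K)=\sum_i(-1)^i\,\mathrm{Lef}\big(\mathrm{gr}_w\,{}^pH^i\mathcal K\big).$$

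The triangles $\mathcal K_1\to\mathcal K_2\to\mathcal K_3$ that we use are open-closed triangles, truncation triangles, and short exact sequences of sheaves or of perverse sheaves. In each of them $\operatorname{Hom}(\mathcal C\mathcal K_1[1],\mathcal K_3)=0$. So maps $u$ compatible with the first two arrows form a morphism of triangles, and $\mathrm{Lef}$ is additive. By the perverse long exact sequence and the exactness of $\mathrm{gr}_w$ [BBD, 5.3.5], so is $\mathrm{Lef}_w$. Moreover $\mathrm{Lef}=\sum_w\mathrm{Lef}_w$.

On $R^\bullet j_*\mathcal L$, the map $u$ is a pull-back followed by a trace map. By the projection formula it commutes with cup product by $\kappa$. Lemma 5.2 therefore shows that $\mathrm{Lef}_w$ vanishes on the extension by zero of $(Rj_*\mathcal L)|_{Z_r}$. Hence
$$\mathrm{Lef}_w(j_!\mathcal L[D])=\mathrm{Lef}_w(Rj_*\mathcal L[D])\qquad\text{for all }w.$$

The complex $j_!\mathcal L[D]$ lies in perverse degrees $\le0$ and has weights $\le D$, so the left side vanishes for $w>D$ [BBD, 5.4.1]. Dually, the right side vanishes for $w<D$. Only $w=D$ remains.

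For $j_!\mathcal L[D]$, the only piece of weight $D$ is $\mathrm{gr}_D\,{}^pH^0$. It is pure, restricts to $\mathcal L[D]$, and has no quotient supported on the boundary. It is therefore $j_{!*}\mathcal L[D]$, which proves the proposition. ∎

This proves Theorem 4.2 when $F\ne\mathbb Q$.

## 6. The boundary terms, case of Witt index one

**6.1.** By Meyer's theorem, the remaining case is $F=\mathbb Q$ with $V$ of Witt index one. By the Hasse–Minkowski theorem, $V$ has Witt index one at some prime $q_0$, and $n\in\{3,4\}$.

The boundary consists of points. The stalks of the intersection complex there lie in degrees $\le n-1$, and so have weights $\le n-1$. Hence, for almost all $q$,
$$\mathrm T(\Phi_q^a,f)-\mathrm T_c(\Phi_q^a,f)=O(q^{(n-1)a/2})\qquad(a\to\infty).\tag{8}$$

The difference $ST^H-ST^H_e$ is a combination of terms $ST^H_M$, indexed by the proper cuspidal Levi subgroups $M$ [Zhu, §8.3]. Suppose the general linear factors of $M$ have total rank at least two. Then no $G$-regular element of $M(\mathbb Q_{q_0})$ comes from $G(\mathbb Q_{q_0})$, as that would produce an isotropic plane. So the constant term $f^H_M$ has zero stable orbital integrals, and $M$ does not contribute.

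This leaves $M=\mathbb G_m\times M_0$. When $f^H_\infty\neq0$, such an $M$ is cuspidal only if $n=3$, and then $M_0=\mathrm{SO}_3$.

**6.2.** Let $n=3$ and $M=\mathbb G_m\times M_0$. For fixed $t$, Harish-Chandra's formula [Zhu, §4.2] expresses the normalized discrete series character at $(t,\gamma)$ as a combination of finite-dimensional characters of $M_0$. Each coefficient is zero or a fixed multiple of $\min(|t|,|t|^{-1})^x$, with $x$ a positive weight. The definition of $ST^H_M$ thus takes the form
$$ST^H_M(f^H_\infty h)=\sum_{t\in\mathbb Q^\times}ST^{M_0}_e\big(g_t\cdot h_M(t,\cdot)\big).\tag{9}$$
Here $g_t$ is a combination of finitely many fixed $h_\varphi$, with coefficients $O(\min(|t|,|t|^{-1})^{1/2})$. For our functions we may replace $ST_e^{M_0}$ by $ST^{M_0}$, by the vanishing in §6.1 for the Levi subgroup $\mathbb G_m^2$.

Take $h=z^H_{\Phi_q^a}*f^H$. The $q$-component of $h_M$ has Satake transform
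$$q^{3a/2}\big(\pm(X^a+X^{-a})\pm z^{M_0}_{q,\Phi_q^a}\big),$$
with signs depending only on $(H,M)$.

In the contribution of $X^{\pm a}$, the element $t$ lies in $q^{\pm a}$ times a fixed finite set, and the functions on $M_0(\mathbb A_f)$ range over a fixed finite set. This contribution is therefore $O(q^{3a/2}q^{-a/2})=O(q^a)$.

By Proposition 2.3 and (5), the other contributions, summed over $H$, $M$ and $t$ with their coefficients, add up to $\mathrm B(\Phi_q^a,f)$. Here
$$\mathrm B(\sigma,f)=\sum_\psi b_\psi(f)\operatorname{tr}\rho_\psi(\sigma)$$
is a finite sum over parameters of $M_0$, and $b_\psi(f)$ is the corresponding combination of the numbers $c_\psi(g_t\cdot f^H_M(t,\cdot))$. It does not depend on $q$. When $n=4$, put $\mathrm B=0$.

**Lemma 6.3.** *We have $\mathrm T=\mathrm S-\mathrm B$.*

*Proof.* Write $(\mathrm T-\mathrm S+\mathrm B)(\Phi_q^a,f)=\sum_\alpha\nu(\alpha)\alpha^a$. By (6), (7), (8) and §6.2, this is $O(q^{(n-1)a/2})$ for almost all $q$. So $\nu$ is supported in $|\alpha|<q^{n/2}$.

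On the other hand, $\nu$ is invariant under $\alpha\mapsto q^n/\bar\alpha$. For $\mathrm T$, this follows from purity and the hard Lefschetz theorem for the ample Hodge line bundle, whose class commutes with Hecke operators. For $\mathrm S$ and $\mathrm B$, it follows from the unitarity of the cuspidal representations $\pi_i$. Hence $\nu=0$, and Lemma 4.3 applies. ∎

**Lemma 6.4.** *We have $\mathrm B=0$.*

*Proof.* We use a form of Langlands's argument separating discrete from continuous spectrum. Fix $\sigma$, and a large prime $v$ at which $f$ is the unit. For $i\in\mathbb Z$, put $f_i=z^G_{v,\Phi_v^i}*f$. Both $\mathrm T(\sigma,f_i)$ and $\mathrm S(\sigma,f_i)$ are exponential sums in $i$, the latter by Lemma 1.4 and Proposition 2.3. By Lemma 6.3, so is $\mathrm B(\sigma,f_i)$.

The $v$-component of $(f_i^H)_M$ has Satake transform $X^i+X^{-i}+z^{M_0}_{v,\Phi_v^i}$. Accordingly,
$$\mathrm B(\sigma,f_i)=\beta(i)+\beta(-i)+\sum_\psi b_\psi(f)\,\chi_\psi(z^{M_0}_{v,\Phi_v^i})\operatorname{tr}\rho_\psi(\sigma),$$
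where $\beta(i)$ is the contribution of $X^i$. We have $\beta(0)=\mathrm B(\sigma,f)$, and $\beta(i)=O(v^{-|i|/2})$ by the estimate in §6.2.

Thus $\beta(i)+\beta(-i)$ is an exponential sum that tends to zero as $i\to\pm\infty$. It must vanish identically. Taking $i=0$ gives the lemma. ∎

The proof of Theorem 4.2, and hence of Theorem 1, is complete.

## 7. Application: Hasse–Weil $L$-functions

**7.1.** Assume $\Sigma=\{u\}$, and let $f$ be the unit of the Hecke algebra of level $K$. Group the terms of Theorem 4.2 according to $\psi=\psi^+\boxplus\psi^-=\boxplus_i\pi_i[d_i]$. This gives
$$\sum_k(-1)^k[\mathbf{IH}^k]=\sum_{\psi,i}a(\psi,i)\,[\rho_{\pi_i[d_i]}],\tag{10}$$
where
$$a(\psi,i)=\sum_{H,\varphi}\ \sum_{\psi^+\boxplus\psi^-=\psi}\pm\,\iota(G,H)\,b(\varphi)\,c_{(\psi^+,\psi^-)}(h_\varphi f^H).$$
The sign is $+$ or $-$ according as $\pi_i[d_i]$ lies in $\psi^+$ or $\psi^-$. These numbers do not depend on $\ell$.

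**Lemma 7.2.** *Each $a(\psi,i)$ is an integer.*

*Proof.* Choose a weight $x$ of $\pi_i[d_i]$ at $u$. The weights of $\varphi^+$ and $\varphi^-$ are disjoint. So the sign above is the number $\epsilon_x(\varphi)=\pm1$ recording which of them has the weight $x$.

By [Ko90, Lem. 9.2] (cf. [Zhu, Lem. 9.5.7]), there is a discrete series representation $\pi_x$ of $G(\mathbb R)$ such that, for all $H$ and $\varphi$,
$$\epsilon_x(\varphi)\,b(\varphi)=(-1)^n\Delta(\varphi,\pi_x),$$
where $\Delta$ is the spectral transfer factor. Now $\sum_\varphi\Delta(\varphi,\pi_x)h_\varphi$ is a transfer of a pseudo-coefficient $f_x$ of $\pi_x$.

Consider the algebra generated by the $z_{v,\tau}$ at places where $K$ is hyperspecial. Finitely many of its characters occur in (10), or on discrete automorphic representations of $G$ with level $K$ and the infinitesimal character of $\xi^\vee$. Choose an element $z$ with value $1$ at $\chi_\psi$ and value $0$ at the other such characters. By strong multiplicity one, $z$ separates $\psi$ from the other parameters in (10).

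Apply (3) to $f_x\cdot(z*f)$. Using Lemma 1.4 and Proposition 2.3, we get
$$(-1)^na(\psi,i)=\sum_{\Pi:\ z(\Pi)=1}m_{\rm disc}(\Pi)\,\dim\Pi_f^K\,\operatorname{Tr}\Pi_\infty(f_x).$$
Each $\operatorname{Tr}\Pi_\infty(f_x)$ is an integer, because irreducible characters are integral combinations of standard ones. ∎

**7.3. Proof of Theorem 2.** Write the right side of (10) as $\sum_kA_k$, with
$$A_k=(-1)^k\sum_\pi m_{\pi,k}[\rho_{\pi,k}].$$
By Lemma 7.2, the $m_{\pi,k}$ are integers. We separate the degrees by a variant of the argument in [Zhu, §9.8].

Let $v$ be a sufficiently large unramified place. By the Jacquet–Shalika bound [JS], the eigenvalues of $\Phi_v$ in $A_k$ have weights strictly between $k-1$ and $k+1$. By self-duality, their multiplicities are invariant under $\alpha\mapsto q_v^k/\alpha$.

Suppose some $A_k$ contains, with non-zero multiplicity, an eigenvalue of weight different from $k$. Take the largest such $k$. By symmetry, $A_k$ contains an eigenvalue of weight strictly between $k$ and $k+1$. This eigenvalue occurs in no other $A_{k'}$, and by purity it does not occur on the left side of (10). This is a contradiction.

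Hence $A_k$ is pure of weight $k$ at almost all places, and Chebotarev's theorem gives $A_k=(-1)^k[\mathbf{IH}^k]$. Restricting to $W_{F_v}$ and using (4) proves the first assertion.

It follows that $\Lambda(\mathbf{IH}^k,s)$ and $\prod_\pi\Lambda(s-k/2,\pi)^{m_{\pi,k}}$ have the same local factors outside a finite set of finite places. This gives the meromorphic continuation. At each remaining place, the factor
$$\varepsilon(s,R)\,L(1-s,R^\vee)/L(s,R)$$
of a Weil–Deligne representation $R$ depends only on the class of its underlying Weil representation. These factors therefore agree on the two sides, and the functional equation follows from those of the $\Lambda(s,\pi)$. ∎
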